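\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\iprod}[2]{\langle #1,#2 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diag}{diag}
\def\MA{{Monge--Amp\`ere }}
\def\KE{{K\"ahler--Einstein }}
\def\vp{\varphi}
\def\eps{\varepsilon}

\begin{document}
\title{A trace inequality for polarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The polarity transform preserves the \MA equation
$\det\nabla^2f=|f|^{-n-2}$, which has a distinguished solution on every
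convex body. We prove a sharp trace norm inequality between the Hessian
of this solution and the Hessian of its polar, valid at an arbitrary pair
of points. It is an identity precisely for simplices, and its
infinitesimal case is Calabi's theorem on the Ricci curvature of
hyperbolic affine spheres. We derive it from a Schwarz lemma for products
of K\"ahler manifolds that involves only Ricci curvature. For holomorphic
maps into a convex domain, this lemma replaces the geometric mean of the
singular values in Yau's Schwarz lemma by their arithmetic mean, with the
same constant. It also gives a Brunn--Minkowski inequality for the \KE
volume forms of all bounded pseudoconvex domains.
\end{abstract}

\section{Introduction}

The Legendre transform $f\mapsto f^\star$ inverts Hessians. If $f$ is
smooth and strongly convex on $\R^n$, then
\begin{equation}\label{LegendreEq}
\nabla^2f(x)\,\nabla^2f^\star(y)=I\qquad\hbox{when }y=\nabla f(x),
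\end{equation}
and so the transform preserves the equation $\det\nabla^2f=1$. Entire
convex solutions of this equation are quadratic, by the theorem of
J\"orgens, Calabi and Pogorelov \cite{J,C1,P}. In other words, they
satisfy \eqref{LegendreEq} at {\it all} pairs $(x,y)$.

Artstein-Avidan and Rubinstein \cite{AR} built a differential calculus
for the polarity transform $f\mapsto f^\circ$. They proposed looking for
polar counterparts of the uses of the Legendre transform, and pointed to
affine differential geometry as a setting for the theory. Their formula
for the Hessian of a polar \cite[Proposition 4.2]{AR} gives
$\det\nabla^2f(x)\det\nabla^2f^\circ(y)=(f(x)f^\circ(y))^{-n-2}$ when $y$
is the polar gradient of $f$ at $x$. Thus the equation preserved by
polarity is
\begin{equation}\label{SelfPolarEq}
\det\nabla^2f=|f|^{-n-2}.
\end{equation}
This equation has a rich supply of global solutions. Every bounded open
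convex set $K\ni0$ carries a negative convex solution $f=f_K$ that
vanishes on $\partial K$ \cite{LN,CY1}; these functions describe the
complete hyperbolic affine spheres. The polar
\begin{equation}\label{PolarDefEq}
f^\circ(y)=\sup_{x\in K}\frac{\iprod xy-1}{|f(x)|}
\end{equation}
is the solution carried by $K^\circ$, the interior of the polar body.

Our goal is to find what polarity says about the two Hessians at an
arbitrary pair $(x,y)\in K\times K^\circ$. Put
\begin{equation}\label{RDefEq}
\rho(x,y)=\frac{1-\iprod xy}{f(x)f^\circ(y)},\qquad
R(x,y)=\begin{pmatrix}\rho&\nabla_y\rho\\
\nabla_x\rho&\nabla_x\nabla_y\rho\end{pmatrix},
\end{equation}
where the derivatives are taken along bases that are orthonormal for
$\nabla^2f(x)/|f(x)|$ and for $\nabla^2f^\circ(y)/|f^\circ(y)|$. The
definition of $f^\circ$ says that $\rho\ge1$, and the two \MA equations
say that $|\det R|=1$. We prove that
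\begin{equation}\label{MainEq}
\|R(x,y)\|_1\le(n+1)\,\rho(x,y)
\qquad\hbox{for all }(x,y)\in K\times K^\circ,
\end{equation}
where $\|\cdot\|_1$ is the sum of the singular values (Theorem
\ref{PolarThm}). No regularity or symmetry of $K$ is assumed. We also
determine the cases of equality (Theorem \ref{EqualityThm}). In
particular, \eqref{MainEq} is an identity exactly when $K$ is a simplex.

The inequality is a special case of a result in complex geometry. Let
$\Omega\subset\CC^n$ be a convex domain containing no complex line, with
its complete metric satisfying $\Ric=-g$. Let $X$ be a complete K\"ahler
manifold, of any dimension, with $\Ric\ge-g$. We show that the singular
values $\lambda_i$ of the differential of every holomorphic map
$X\to\Omega$ satisfy
\begin{equation}\label{SchwarzIntroEq}
\sum_i\lambda_i\le n
\end{equation}
(Theorem \ref{ConvexThm}). For $\dim X=n$, Yau's Schwarz lemma for volume
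forms \cite{Y} gives $\prod\lambda_i\le1$. The bound
\eqref{SchwarzIntroEq} is attained for every $\Omega$, and for $p>1$
there is no bound $\sum\lambda_i^p\le cn$ with $c$ independent of $n$.
In turn, \eqref{SchwarzIntroEq} comes from a Schwarz lemma for maps from
a product of K\"ahler manifolds to an arbitrary target with $\Ric\le-g$
(Theorem \ref{ProductThm}).

The closest earlier result to \eqref{MainEq} is Calabi's theorem that a
complete hyperbolic affine sphere has nonpositive Ricci curvature
\cite{C2}, on which the theory of the canonical barrier of a cone rests
\cite{Hi,Fo}. It is the second order term of \eqref{MainEq} along
$\{\rho=1\}$. Integrating Calabi's estimate controls the logarithms of the
singular values of $R$ in the $\ell_2$ norm, which does not yield a
dimension-free bound for their mean. On the complex side, the Schwarz
lemmas of Yau, Royden and Ni \cite{Y,Ro,Ni} that control more than the
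Jacobian assume negativity of the bisectional, holomorphic sectional or
$k$-Ricci curvature of the target. We make no such assumption. The
invariant metrics of a convex domain are known to be comparable, with
constants depending on the dimension \cite{Fr}. Hu and Sheng \cite{HS}
recently proved that the \KE potential of a smooth strictly convex domain
is strictly convex; Corollary \ref{HessianCor} below is a quantitative
form of its convexity.

Our proof combines the Ahlfors--Yau maximum principle \cite{Ah,Y} with
doubling of variables \cite{IL,An}. The new point is to couple the
factors of the product through the linear maps that maximize a
determinant. With this choice only Ricci curvature enters the
computation.

Section \ref{NegativeSec} collects what we need about \eqref{SelfPolarEq}
and relates it to cones and tube domains. Section \ref{ProductSec} proves
the Schwarz lemma for products, and Section \ref{ConvexSec} applies it to
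convex domains. Inequality \eqref{MainEq} is proved in Section
\ref{TraceSec}. In Section \ref{VariationSec} we compute the variation of
its deficit and settle the case of equality. Section \ref{MinkowskiSec}
contains the Brunn--Minkowski inequality.

\section{Polars of negative functions}\label{NegativeSec}

The facts in this section are known, and we record them with the
normalizations used later. A K\"ahler metric is written as
$|\xi|^2=\sum g_{i\bar j}\xi_i\bar\xi_j$, with
$\Ric_{i\bar j}=-\partial_i\partial_{\bar j}\log\det g$ and
$\Delta=\sum g^{i\bar j}\partial_i\partial_{\bar j}$. Manifolds are
connected. A {\it contraction} is a linear map of operator norm at most
one between inner product spaces. We shall often use that
$\|B\|_1=\max\,{\rm Re}\tr(BU)$, the maximum being over contractions $U$.
The Hilbert--Schmidt norm is $\|\cdot\|_2$.

\begin{thm}{\rm (Cheng--Yau \cite{CY2}, Mok--Yau \cite{MY})}\label{KEThm}
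A domain $\Omega\subset\CC^n$ that is biholomorphic to a bounded
pseudoconvex domain carries a unique complete K\"ahler metric $g$ with
$\Ric=-g$.
\end{thm}

We call such domains {\it admissible} and always give them this metric.
The function $\vp=\vp_\Omega=\log\det g$ satisfies
$\vp_{i\bar j}=g_{i\bar j}$. A convex domain containing no complex line is
admissible, since after an affine change of coordinates it lies in a
product of half-planes.

Let $P\subset\R^m$ be an open convex set containing no line. The tube
$P+i\R^m$ is admissible, and by uniqueness its potential $\vp$ depends
only on the real part. The {\it canonical potential} of $P$ is
$F=F_P=\frac12(\vp+m\log2)$. It satisfies
\begin{equation}\label{CanonicalEq}
g_{i\bar j}=\tfrac12F_{ij},\qquad \det\nabla^2F=e^{2F}.
\end{equation}
The metric $\nabla^2F$ on $P$ is complete. Conversely, a solution of
$\det\nabla^2F=e^{2F}$ whose Hessian is a complete metric on $P$ defines a
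complete metric on the tube, and so equals $F_P$.

By a {\it cone} we mean an open convex cone $C\subset\R^m$ containing no
line. Its dual is
$C^*=\{y:\iprod xy>0\hbox{ for all }x\in\overline C\setminus\{0\}\}$.
Uniqueness gives $F_C(tx)=F_C(x)-m\log t$. Writing $x^*=-\nabla F_C(x)$
and differentiating, we get
\begin{equation}\label{EulerEq}
\iprod x{x^*}=m,\qquad \nabla^2F_C(x)\,x=x^*,\qquad
\nabla^3F_C(x)(x,\cdot,\cdot)=-2\nabla^2F_C(x).
\end{equation}
The next statement is the duality of hyperbolic affine spheres \cite{Gi}.
For this form of it see \cite{Hi,Fo}.

\begin{prop}\label{DualityProp}
The function $F_C$ tends to $+\infty$ at $\partial C$. The map
$x\mapsto x^*$ is a diffeomorphism of $C$ onto $C^*$, and
\[
F_{C^*}(x^*)=-F_C(x),\qquad \nabla^2F_{C^*}(x^*)=(\nabla^2F_C(x))^{-1}.
\]
\end{prop}

Now let $K\subset\R^n$ be a bounded open convex set containing the origin.
Put $m=n+1$, $C=\{t(1,x):t>0,\ x\in K\}$ and $F=F_C$. Then
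$C^*=\{t(1,-y):t>0,\ y\in K^\circ\}$. Define
\[
f_K(x)=-\sqrt m\,e^{-F(1,x)/m},\qquad
\hat x=\frac{\sqrt m\,(1,x)}{|f_K(x)|},\qquad
\check y=\frac{\sqrt m\,(1,-y)}{|f_{K^\circ}(y)|}.
\]
The maps $x\mapsto\hat x$ and $y\mapsto\check y$ parametrize the
hypersurfaces $\{F_C=0\}$ and $\{F_{C^*}=0\}$.

\begin{lem}\label{BodyLem}
Let $f=f_K$ and $h=\nabla^2f/|f|$.
(i) The Gram matrix of $\hat x,\partial_1\hat x,\dots,\partial_n\hat x$
with respect to $\nabla^2F(\hat x)$ is $m\diag(1,h)$.
(ii) The function $f$ is convex, tends to zero at $\partial K$, and solves
\eqref{SelfPolarEq}.
(iii) We have $f^\circ=f_{K^\circ}$ on $K^\circ$, and
$\iprod{\hat x}{\check y}=m\rho(x,y)$. Moreover, $\rho(x,y)=1$ if and
only if $\check y=\hat x^*$.
\end{lem}

\begin{proof}
Since $f\hat x$ is affine in $x$, the vector
$\partial_i\partial_j\hat x-h_{ij}\hat x$ is a combination of the
$\partial_k\hat x$. Differentiating $F(\hat x)=0$ twice therefore gives
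\[
\iprod{\partial_i\hat x}{\hat x^*}=0,\qquad
\nabla^2F(\partial_i\hat x,\partial_j\hat x)
=\iprod{\partial_i\partial_j\hat x}{\hat x^*}=mh_{ij}.
\]
With \eqref{EulerEq} this proves (i). The $m$ vectors in (i) have
determinant $m^{m/2}|f|^{-m}$, and $\det\nabla^2F(\hat x)=1$. Hence $h>0$
and $\det h=|f|^{-2m}$, which is \eqref{SelfPolarEq}. The boundary values
come from Proposition \ref{DualityProp}.

For (iii), write $\check y=b^*$, so that $F(b)=0$. By strict convexity of
$F$ we have $\iprod{\hat x}{b^*}\ge\iprod b{b^*}=m$, with equality exactly
when $\hat x=b$. This says that $1-\iprod xy\ge f(x)f_{K^\circ}(y)$, with
equality at exactly one $x$.
\end{proof}

\section{A Schwarz lemma for products}\label{ProductSec}

Let $\Phi:X\to Y$ be a holomorphic map between K\"ahler manifolds of the
same dimension. Suppose that $X$ is complete with $\Ric\ge-g$, and that
$Y$ has $\Ric\le-g$. Yau's lemma \cite{Y} states that
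$|\det d\Phi|\le1$. (It holds under a somewhat weaker assumption on $X$.)
Here and below, the modulus of a determinant is computed in orthonormal
bases. When the source is a product we consider the following quantity.

\begin{definition}
Let $X_1,\dots,X_k,Y$ be K\"ahler manifolds, with $\dim Y=n$, and let
$\Phi:X_1\times\dots\times X_k\to Y$ be holomorphic. Denote by $\Phi_j$
its differential in the $j$-th variable. The {\rm mixed Jacobian} of
$\Phi$ at $p=(p_1,\dots,p_k)$ is
\[
J_\Phi(p)=\max\Big|\det\sum_{j=1}^k\Phi_j(p)\,U_j\Big|,
\]
where each $U_j$ ranges over the contractions $\CC^n\to T_{p_j}X_j$.
\end{definition}

The function $J_\Phi$ is continuous. Note that $(U_1,\dots,U_k)$ may have
norm $\sqrt k$ in the product metric, so estimates for that metric lose a
factor $k^{n/2}$. The next lemma supplies an operator better suited to
$J_\Phi$ than the Laplacian of the product.

\begin{lem}\label{PointLem}
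Suppose that $\Ric\ge-g$ on each $X_j$ and $\Ric\le-g$ on $Y$. Put
$Q=J_\Phi^{2/n}$, and let $p$ be a point with $Q(p)>0$. Then there are a
smooth function $q$ near $p$ with $0<q\le Q$ and $q(p)=Q(p)$, and finitely
many $(1,0)$-vectors $\zeta$ at $p$, such that the operator
$Lv=\sum_\zeta\partial\bar\partial v(\zeta,\bar\zeta)$ has the following
properties.
(i) If $v$ depends only on the $j$-th variable, then $Lv=\Delta v(p_j)$.
(ii) $L\log q\ge Q(p)-1$.
\end{lem}

\begin{proof}
Take holomorphic normal coordinates $z_j$ centered at $p_j$. Write the
metric of $X_j$ as $|\xi|^2=\xi^*G_j\xi$, and its Ricci form at $p_j$ as
$\xi^*R_j\xi$. Thus $G_j=I+O(|z_j|^2)$ and $R_j\ge-I$. The K\"ahler
condition gives
$\sum_a\partial_a\partial_{\bar a}g_{i\bar l}
=\sum_a\partial_i\partial_{\bar l}g_{a\bar a}$, so
\begin{equation}\label{RicciEq}
\Delta G_j(0)=-R_j.
\end{equation}
Take coordinates near $\Phi(p)$ in which the matrix $H$ of the metric of
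$Y$ equals $I$ at $\Phi(p)$. The $\Phi_j$ are now holomorphic
matrix-valued functions.

Let $U_1,\dots,U_k$ be matrices that realize $J_\Phi(p)$, and set
\[
S_0(z)=\sum_j\Phi_j(z)U_j,\qquad
S(z)=\sum_j\Phi_j(z)\,G_j(z_j)^{-1/2}U_j .
\]
Each $G_j^{-1/2}U_j$ is a contraction into $T_{z_j}X_j$. Hence the function
$q$ defined by
\[
q^n=|\det S|^2\,(\det H)\circ\Phi
\]
is smooth near $p$, is at most $Q$, and equals $Q$ at $p$.

We first use the maximality of the $U_j$. Consider the square matrices
$P_j=U_jS(0)^{-1}\Phi_j(0)$. Let $V$ be a contraction of $T_{p_j}X_j$. For
$0\le t\le1$ we may replace $U_j$ by $((1-t)I+tV)U_j$, and differentiating
the logarithm of the determinant at $t=0$ gives
${\rm Re}\tr((V-I)P_j)\le0$. As $V$ is arbitrary,
$\|P_j\|_1\le{\rm Re}\tr P_j$. This forces $P_j$ to be Hermitian and
nonnegative. Thus
\begin{equation}\label{WeightsEq}
P_j\ge0,\qquad \sum_j\tr P_j=\tr\big(S(0)^{-1}S(0)\big)=n.
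\end{equation}

Next we choose the vectors $\zeta$. Let $\eps_1,\dots,\eps_n$ be the
standard basis of $\CC^n$. We take the $n$ vectors
\[
\zeta_\alpha=(U_1\eps_\alpha,\dots,U_k\eps_\alpha),
\]
and also, for each $j$, the columns of $(I-U_jU_j^*)^{1/2}$, regarded as
tangent to the $j$-th factor. If $\zeta^{(j)}$ denotes the $j$-th
component of $\zeta$, then
$\sum_\zeta\zeta^{(j)}(\zeta^{(j)})^*=U_jU_j^*+(I-U_jU_j^*)=I$. This
proves (i).

Since $G_j^{-1/2}=I-\frac12(G_j-I)+O(|z|^4)$, we have
\[
\log|\det S|^2=\log|\det S_0|^2-\sum_j\tr\big((G_j-I)P_j\big)+O(|z|^3).
\]
The first term on the right is pluriharmonic, and each term in the sum
depends on one variable only. By (i), \eqref{RicciEq} and
\eqref{WeightsEq},
\[
L\log|\det S|^2=\sum_j\tr(R_jP_j)\ge-n.
\]
On the other hand, $d\Phi(\zeta_\alpha)=S(0)\eps_\alpha$. The curvature
assumption on $Y$ and the arithmetic-geometric mean inequality give
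\[
L\big((\log\det H)\circ\Phi\big)\ge\sum_\zeta|d\Phi(\zeta)|^2
\ge\|S(0)\|_2^2\ge n|\det S(0)|^{2/n}=nQ(p).
\]
Adding the last two inequalities proves (ii).
\end{proof}

\begin{thm}{\rm (Schwarz lemma for products)}\label{ProductThm}
Let $X_1,\dots,X_k$ be complete K\"ahler manifolds with $\Ric\ge-g$, of
arbitrary dimensions, and let $Y$ be a K\"ahler manifold with
$\Ric\le-g$. Then every holomorphic map
$\Phi:X_1\times\dots\times X_k\to Y$ satisfies $J_\Phi\le1$.
\end{thm}

\begin{proof}
A complete manifold with Ricci curvature bounded below carries a smooth
proper nonnegative function with bounded gradient and bounded Laplacian
\cite[Chapter I, Theorem 4.2]{SY}. Let $r_j$ be such a function on $X_j$,
with $r_j=0$ if $X_j$ is compact. For $T\ge1$ put
$\psi_j=-2\log(1-r_j/T)\ge0$ on $\{r_j<T\}$. Then
\[
\Delta\psi_j=\frac{2\Delta r_j}{T(1-r_j/T)}
+\frac{2|\partial r_j|^2}{T^2(1-r_j/T)^2}\le\frac cT\,e^{\psi_j},
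\]
with $c$ independent of $T$ and $j$.

Let $\psi=\sum\psi_j$ and $Q=J_\Phi^{2/n}$. The continuous function
$Qe^{-\psi}$ tends to zero at the boundary of the relatively compact set
$\prod\{r_j<T\}$. Unless it vanishes identically, it attains a positive
maximum at some point $p$. Take $q$ and $L$ from Lemma \ref{PointLem}. The
smooth function $\log q-\psi$ has a local maximum at $p$, so
\[
Q(p)-1\le L\log q\le L\psi=\sum_j\Delta\psi_j(p_j)
\le\frac{kc}T\,e^{\psi(p)}.
\]
Therefore $Qe^{-\psi}\le1+kc/T$ on $\prod\{r_j<T\}$. Letting $T\to\infty$
at a fixed point gives $Q\le1$.
\end{proof}

\begin{rem}{\rm
When all the $X_j$ and $Y$ are discs, this is the classical inequality
$\sum(1-|z_j|^2)|\partial_j\Phi|\le1-|\Phi|^2$ on the polydisc; see
\cite{Kn}. That inequality is proved by restricting $\Phi$ to a diagonal
disc. A general product has no diagonal, and the vectors $\zeta_\alpha$
take its place at the one point where it is needed.
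}\end{rem}

\section{Maps into convex domains}\label{ConvexSec}

In a convex domain two maps can be averaged, a familiar device in one
variable (see, e.g., \cite[\S3.5]{Ch}). We apply Theorem \ref{ProductThm}
to the average of a given map and the identity. Differentiating the
determinant then produces a trace, as in Lewis' theorem on ellipsoids of
maximal volume \cite{Le}.

For a linear map $B$ from the tangent space at a point $x$ to the tangent
space at a point $w$, we write $\|B\|_{x,w}$ for its trace norm with
respect to the metrics at these points. All tangent spaces of a domain are
identified with the ambient vector space.

\begin{thm}{\rm (Trace norm Schwarz lemma)}\label{ConvexThm}
Let $\Omega\subset\CC^n$ be a convex domain containing no complex line,
let $X$ be a complete K\"ahler manifold with $\Ric\ge-g$, and let
$u:X\to\Omega$ be holomorphic. Then for all $x\in X$ and $w\in\Omega$,
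\begin{equation}\label{ConvexEq}
\|du_x\|_{x,w}\le n+\tfrac12\,d\vp_w\big(w-u(x)\big),
\end{equation}
where $d\vp$ is the real differential of $\vp_\Omega$. In particular,
$\|du_x\|_{x,u(x)}\le n$.
\end{thm}

\begin{proof}
For $0\le t\le1$ the map $\Phi(w,x)=(1-t)w+tu(x)$ sends $\Omega\times X$
to $\Omega$. Fix $w$ and $x$. Let $U_1:\CC^n\to T_w\Omega$ be an isometry,
so that its ordinary determinant has modulus $e^{-\vp(w)/2}$. Choose a
contraction $U_2:\CC^n\to T_xX$ for which $B=U_1^{-1}\,du_x\,U_2$ has
trace $\|du_x\|_{x,w}$. By Theorem \ref{ProductThm},
\[
\log\big|\det\big((1-t)I+tB\big)\big|
+\tfrac12\vp\big((1-t)w+tu(x)\big)-\tfrac12\vp(w)\le0 .
\]
The left side vanishes at $t=0$, so its derivative there is at most zero.
This is \eqref{ConvexEq}.
\end{proof}

Since $w$ need not be $u(x)$, the theorem has content even when $u$ is the
identity. It then compares the metric at two points.

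\begin{cor}\label{HessianCor}
Let $z,w\in\Omega$, and let $\lambda_1^2,\dots,\lambda_n^2$ be the
eigenvalues of $g(w)$ with respect to $g(z)$, where $\lambda_i>0$. Then
\[
\sum_{i=1}^n(\lambda_i-1-\log\lambda_i)
\le\tfrac12\big(\vp(z)-\vp(w)-d\vp_w(z-w)\big).
\]
Consequently, for every real direction $v$,
\begin{equation}\label{ThirdOrderEq}
\big\|g^{-1/2}(\partial_vg)\,g^{-1/2}\big\|_2^2\le2\,\partial_v^2\vp .
\end{equation}
\end{cor}

\begin{proof}
Apply \eqref{ConvexEq} to the identity and subtract
$\sum\log\lambda_i=\frac12(\vp(w)-\vp(z))$. Then put $z=w+tv$ and compare
the terms of order $t^2$.
\end{proof}

For real convex sets we use the metrics $\nabla^2F_P$.

\begin{cor}\label{RealCor}
Let $P_j\subset\R^{m_j}$, $j=1,2$, be open convex sets containing no line.
Let $T$ be an affine map with $T(P_1)\subset P_2$. Then for all $a\in P_1$
and $b\in P_2$,
\[
\|dT\|_{a,b}\le m_2+\iprod{\nabla F_{P_2}(b)}{b-T(a)}.
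\]
\end{cor}

\begin{proof}
The complexification of $T$ maps the tube over $P_1$ into the tube over
$P_2$. Apply Theorem \ref{ConvexThm} to it. The factor $\frac12$ in
\eqref{CanonicalEq} occurs in both metrics and does not affect the
singular values, and $\frac12d\vp=dF_{P_2}$.
\end{proof}

One may ask whether the trace norm can be replaced by a stronger mean of
the singular values. It cannot, because a single singular value may
account for a fixed fraction of the bound.

\begin{prop}\label{OptimalProp}
For each $m\ge2$ there is a holomorphic map from the disc to an admissible
convex domain in $\CC^m$ whose differential has norm at least
$4(m-1)/\pi^2$ at some point.
\end{prop}

\begin{proof}
Let $n=m-1$, $C=\{(t,x)\in\R\times\R^n:\max|x_i|<t\}$ and $a=(1,0)$. The
function $F_C$ is invariant under signed permutations of the $x_i$. With
\eqref{EulerEq} this gives $a^*=(m,0)$ and
$\nabla^2F_C(a)=\diag(m,\gamma^2I)$ for some $\gamma>0$.

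The canonical potential of $(-1,1)^n$ is
$\sum\log\big(\frac\pi2\sec\frac{\pi x_i}2\big)$, whose Hessian at the
origin is $\frac{\pi^2}4I$. Corollary \ref{RealCor}, applied to
$x\mapsto(1,x)$ at the points $0$ and $a$, gives $2n\gamma/\pi\le m$.

Now $C^*=\{(s,y):\sum|y_i|<s\}$, and its metric at $a^*$ is
$\diag(m^{-1},\gamma^{-2}I)$. The map $\tau\mapsto(m,m\tau,0,\dots,0)$
sends $(-1,1)$ into $C^*$, and its differential at $0$ has norm
$2m/(\pi\gamma)\ge4n/\pi^2$. Its complexification maps a strip, which is
biholomorphic to the disc, into the tube over $C^*$.
\end{proof}

\section{The trace inequality}\label{TraceSec}

For cones, Corollary \ref{RealCor} takes a symmetric form. A {\it frame}
at $a\in C$ is a basis that is orthonormal for $\nabla^2F_C(a)$.

\begin{thm}\label{ConeThm}
Let $C_1\subset\R^{m_1}$ and $C_2\subset\R^{m_2}$ be cones, and let
$\beta$ be a bilinear form that is nonnegative on $C_1\times C_2$. If
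$(e_i)$ is a frame at $a_1\in C_1$ and $(e_j')$ is a frame at
$a_2\in C_2$, then
\[
\big\|\big(\beta(e_i,e_j')\big)_{i,j}\big\|_1\le\beta(a_1,a_2).
\]
\end{thm}

\begin{proof}
Write $\beta(x,y)=\iprod{Tx}y$. By adding
$\eps\iprod x{a_1^*}\iprod y{a_2^*}$ to $\beta$ and letting $\eps\to0$, we
may assume that $T(C_1)\subset C_2^*$. Let $b=a_2^*\in C_2^*$. By
Proposition \ref{DualityProp}, the basis dual to $(e_j')$ is a frame at
$b$, so the left side is $\|T\|_{a_1,b}$. Also
$-\nabla F_{C_2^*}(b)=\nabla^2F_{C_2^*}(b)\,b=a_2$, by \eqref{EulerEq} and
the same proposition. Corollary \ref{RealCor} now bounds the left side by
$m_2-\iprod{a_2}{b-Ta_1}=\beta(a_1,a_2)$.
\end{proof}

For polarity we obtain:

\begin{thm}{\rm (Trace inequality for polarity)}\label{PolarThm}
Let $K\subset\R^n$ be a bounded open convex set containing the origin, let
$f=f_K$, and define $\rho$ and $R$ by \eqref{RDefEq}. Then on all of
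$K\times K^\circ$,
\[
|\det R|=1,\qquad \|R\|_1\le(n+1)\rho,\qquad
\|\nabla_x\nabla_y\rho\|_1\le n\rho .
\]
\end{thm}

\begin{proof}
By Lemma \ref{BodyLem}(i), we get a frame at $\hat x$ by taking $\hat x$
and its derivatives along an $h$-orthonormal basis, and dividing them by
$\sqrt m$. We get a frame at $\check y\in C^*$ in the same way. As
$\iprod{\hat x}{\check y}=m\rho$, the matrix of the pairing
$\iprod\cdot\cdot$ in these frames is $R$. Both frames have determinant
$\pm1$, because the two potentials vanish at $\hat x$ and $\check y$. This
proves the first claim, and Theorem \ref{ConeThm} proves the second. The
third follows since the trace norm of a block matrix is at least the sum
of the trace norms of its diagonal blocks.
\end{proof}

Theorem \ref{ConeThm} also has a dual form. It is a counterpart, for
arbitrary cones, of the separable balls of Gurvits and Barnum \cite{GB}.

\begin{cor}
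In the setting of Theorem \ref{ConeThm}, let $(Z_{ij})$ be a matrix of
operator norm at most one. Then
$a_1\otimes a_2+\sum Z_{ij}\,e_i\otimes e_j'$ lies in the closed convex
hull of $\{x\otimes y:x\in C_1,\ y\in C_2\}$.
\end{cor}

\begin{proof}
Every linear functional that is nonnegative on this closed convex cone is
a form $\beta$ as in Theorem \ref{ConeThm}, and so is nonnegative on the
given tensor.
\end{proof}

\begin{rem}{\rm
Let $(e_i)$ be a frame at a point of a cone $C$, let $F=F_C$, and define
symmetric matrices $S_k$ by
\begin{equation}\label{CubicEq}
(S_k)_{ij}=-\tfrac12\nabla^3F(e_i,e_j,e_k).
\end{equation}
For the tube over $C$, inequality \eqref{ThirdOrderEq} reads
$\|S_k\|_2\le1$. The Ricci curvature of $\nabla^2F$ in the direction $e_k$
is $\|S_k\|_2^2-1$, so this is Calabi's theorem \cite{C2}, in the form
given in \cite{Fo}. Thus \eqref{ThirdOrderEq} extends Calabi's estimate
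from cones to all admissible convex domains in $\CC^n$.
}\end{rem}

\begin{rem}{\rm
The \MA equation cannot be dispensed with. Suppose that a smooth function
$G$ with $\nabla^2G>0$ on a domain in $\R^m$ satisfies
$\|I\|_{a,b}\le m+\iprod{\nabla G(b)}{b-a}$ for all $a,b$, where the norm
is taken with respect to $\nabla^2G$. Equality holds at $a=b$.
Differentiating in $a$ there gives $d\log\det\nabla^2G=2\,dG$, so
$\det\nabla^2G$ is a constant multiple of $e^{2G}$.
}\end{rem}

\section{Variation of the deficit}\label{VariationSec}

In this section $C_1\subset C_2$ are cones in $\R^m$, with canonical
metrics $g_1$ and $g_2$. By Corollary \ref{RealCor} and \eqref{EulerEq},
the {\it deficit}
\[
D(a,b)=\iprod a{b^*}-\|I\|_{a,b},\qquad a\in C_1,\ b\in C_2,
\]
is nonnegative. It is smooth, since the trace norm is smooth on invertible
matrices. We shall find its zeros.

\subsection{First variation}

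We begin with a single cone $C$, with $F=F_C$ and $g=\nabla^2F$. We
identify a frame with the matrix $E$ whose columns are $e_1,\dots,e_m$, so
that $g^{-1}=EE^T$. For each $k$, let $x$ move along the geodesic with
initial velocity $e_k$, and let $E$ move by parallel transport. A dot
denotes the derivative along this $k$-th geodesic. The matrix $S_k$ is
defined by \eqref{CubicEq} in the moving frame.

\begin{lem}\label{FrameLem}
We have $\dot E=ES_k$. At the initial point,
\[
\sum_k\ddot x=x,\qquad \sum_k(x^*)\,\ddot{}=x^*,\qquad \sum_k\dot S_k=0 .
\]
\end{lem}

\begin{proof}
The Christoffel symbols of $g$ are
$\Gamma_{ij}^l=\frac12F^{lp}F_{ijp}$, which gives $\dot E=ES_k$.
Differentiating \eqref{CanonicalEq} gives
$\tr S_j=-dF(e_j)=g(e_j,x)$. Let $\eps_k$ be the standard basis of $\R^m$.
As $(S_k)_{ij}$ is symmetric in all three indices, it follows that
$\sum_kS_k\eps_k=E^{-1}x$. Now $\dot x=E\eps_k$ and
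$(x^*)\,\dot{}=-g\dot x=-(E^T)^{-1}\eps_k$. Differentiating again and
summing gives the first two identities.

The covariant derivative of $\nabla^3F$ has components
\[
F_{ijkl}-\tfrac12F^{pq}
\big(F_{lip}F_{qjk}+F_{ljp}F_{qik}+F_{lkp}F_{qij}\big),
\]
so it is symmetric in all four indices. Hence the divergence
$\sum_k\dot S_k$ of the tensor $S$ equals the covariant derivative of its
trace $-dF$. This vanishes, because \eqref{EulerEq} gives
$\Gamma_{ij}^lF_l=-\frac12F_{ijp}x_p=F_{ij}$.
\end{proof}

We return to the two cones. Given frames $E$ at $a\in C_1$ and $E'$ at
$b\in C_2$, put $M=(E')^{-1}E$, so that $\|I\|_{a,b}=\|M\|_1$. Let $M=ON$
be the polar decomposition, with $O$ orthogonal and $N$ positive definite.
The map
\[
A(a,b)=E'OE^{-1}=EN^{-1}E^{-1}
\]
does not depend on the frames. It is an isometry from $g_1(a)$ to
$g_2(b)$, and it is positive and self-adjoint with respect to $g_1(a)$.

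Given $E$, we take $E'=A(a,b)E$, so that $O=I$ and $M=N$. We move $(a,E)$
and $(b,E')$ along their $k$-th geodesics at the same time. The initial
velocity in $C_1\times C_2$ is
\[
V_k=(e_k,\,A(a,b)e_k).
\]
Write $S_k$ and $S_k'$ for the matrices \eqref{CubicEq} of the two frames,
and $O_k$ for the initial value of $\dot O$. By Lemma \ref{FrameLem},
\begin{equation}\label{FirstVarEq}
\dot M=MS_k-S_k'M,\qquad V_kA=E'(S_k'+O_k-S_k)E^{-1}.
\end{equation}

\subsection{Second variation}

Choose a smooth field of frames on $C_1$, for instance $E=g_1^{-1/2}$. The
$V_k$ are then smooth vector fields on $C_1\times C_2$. Let
${\cal L}v=\sum_k\Hess v(V_k,V_k)$, where the Hessian is that of the
product metric.

\begin{prop}{\rm (Second variation of the deficit)}\label{SecondVarProp}
We have
\[
{\cal L}D=2D-\sum_k\tr\big(M(S_k-S_k')^2\big)
-\sum_k\tr\big(O_kMO_k^T\big).
\]
\end{prop}

\begin{proof}
The operator ${\cal L}$ is the sum of the second derivatives along the $m$
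geodesics above. By Lemma \ref{FrameLem},
\[
{\cal L}\iprod a{b^*}
=2\iprod a{b^*}-2\sum_k\iprod{E\eps_k}{(E'^T)^{-1}\eps_k}
=2\iprod a{b^*}-2\tr M=2D .
\]
Along each geodesic,
\[
\|M\|_1=\tr N=\tr M+\tfrac12\tr\big((O-I)N(O-I)^T\big).
\]
The second derivative of the last term at the initial point is
$\tr(O_kMO_k^T)$. Differentiating \eqref{FirstVarEq} gives
\[
\ddot M=MS_k^2-2S_k'MS_k+S_k'^2M+M\dot S_k-\dot S_k'M .
\]
The last two terms sum to zero over $k$, by Lemma \ref{FrameLem}. At the
initial point $M$, $S_k$ and $S_k'$ are symmetric, so the trace of the
first three terms is $\tr(M(S_k-S_k')^2)$.
\end{proof}

We shall use Bony's maximum principle \cite[Th\'eor\`eme 3.1]{Bo} in the
following form. Let $V_0,\dots,V_m$ be smooth vector fields and let
$c\ge0$ be a constant. If a smooth function $v\ge0$ satisfies
$\sum_{k\ge1}V_k^2v+V_0v\le cv$, then its zero set is invariant under the
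flow of every combination of $V_1,\dots,V_m$ with smooth coefficients.

\begin{thm}\label{EqualityThm}
We have $D(a,b)=0$ if and only if $C_1=C_2$ and there is a splitting
$\R^m=W_1\oplus\dots\oplus W_r$, $r\ge1$, with projections $\pi_j$, such
that
\[
C_1=\pi_1C_1\times\dots\times\pi_rC_1,\qquad
b=\sum_jt_j\pi_ja\quad\hbox{for some }t_j>0.
\]
\end{thm}

\begin{proof}
Suppose there is such a splitting. Up to a constant, the canonical
potential is the sum of those of the factors. By homogeneity, both
$\iprod a{b^*}$ and $\|I\|_{a,b}$ equal $\sum t_j^{-1}\dim W_j$.

Conversely, every zero of $D$ is a minimum, so ${\cal L}D\ge0$ there. By
Proposition \ref{SecondVarProp} we have $S_k=S_k'$ and $O_k=0$ at such a
point. Hence \eqref{FirstVarEq} gives
\begin{equation}\label{ConstantEq}
V_kA=0\quad\hbox{on }\{D=0\},\qquad k=1,\dots,m.
\end{equation}
The same proposition gives ${\cal L}D\le2D$ everywhere, so Bony's
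principle applies to $D$.

Let $D(a,b)=0$ and $A_0=A(a,b)$. Given $x\in C_1$, put $v=x-a$. The vector
field $(v,Av)$ is a combination of the $V_k$ with smooth coefficients. Its
integral curve through $(a,b)$ has the form $(a+tv,b(t))$. The two
components have the same speed and $g_2$ is complete, so the curve exists
for $0\le t\le1$. It stays in $\{D=0\}$. By \eqref{ConstantEq}, $A=A_0$
along it, and so $b(1)=b+A_0(x-a)$.

Thus the affine map $\gamma(x)=b+A_0(x-a)$ sends $C_1$ into $C_2$, and
$A(x,\gamma(x))=A_0$ for all $x\in C_1$. In particular $\gamma$ is a local
isometry, and it is onto because $g_1$ is complete. It must send apex to
apex, so $C_2=A_0C_1$ and $b=A_0a$.

The map $A_0$ is positive and self-adjoint with respect to $g_1(x)$ for
every $x$. Let $t_j$ be its eigenvalues and $W_j$ its eigenspaces. These
spaces are mutually orthogonal for $\nabla^2F_{C_1}$ at every point. The
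fibers of $\pi_j$ in $C_1$ are convex, so for $w\in W_j$ the function
$\partial_wF_{C_1}$ depends only on $\pi_jx$. It follows that $g_1$ extends
smoothly to the connected open set $\prod\pi_jC_1\supset C_1$. As $g_1$ is
complete, this set contains no boundary point of $C_1$, and therefore
equals $C_1$. Finally, $A_0=\sum t_j\pi_j$ preserves the product, so
$C_2=C_1$.
\end{proof}

\begin{cor}
Equality holds in \eqref{MainEq} on all of $K\times K^\circ$ if and only
if $K$ is a simplex. If the cone over $K$ is not a nontrivial product,
equality holds only where $\rho=1$.
\end{cor}

\begin{proof}
Take $C_1=C_2=C$, the cone over $K$. Then
$(n+1)\rho-\|R\|_1=D(\hat x,b)$, where $b^*=\check y$. If $C$ is not a
product and this vanishes, then $b$ is a multiple of $\hat x$. Both points
lie on $\{F_C=0\}$, so $b=\hat x$ and $\rho=1$.

Since $D(sa,tb)=(s/t)D(a,b)$, equality on $K\times K^\circ$ means that
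$D\equiv0$. The deficit of a product is the sum of the deficits of its
factors, and the deficit of a half-line is zero. Hence $D\equiv0$ when $C$
is simplicial. Conversely, by Theorem \ref{EqualityThm}, a cone of
dimension at least two with $D\equiv0$ is a nontrivial product, and its
factors again have $D\equiv0$. By induction it is a product of half-lines.
\end{proof}

For cones that admit a compact quotient, Tamburelli \cite{T} obtained a
splitting from a null direction of the Ricci tensor, which is the
infinitesimal counterpart of a zero of $D$.

\section{Minkowski addition}\label{MinkowskiSec}

Convexity entered Section \ref{ConvexSec} only through the inclusion
$(1-t)\Omega+t\Omega\subset\Omega$. We end with a statement that needs no
convexity. For an admissible domain $\Omega\subset\CC^n$ put
\[
r_\Omega=e^{-\vp_\Omega/2n}=(\det g)^{-1/2n}.
\]
For a simply connected planar domain this is a constant multiple of the
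conformal radius.

\begin{thm}{\rm (Brunn--Minkowski inequality)}
Let $\Omega_1,\Omega_2,\Omega\subset\CC^n$ be admissible domains, for
instance bounded pseudoconvex ones, with $\Omega_1+\Omega_2\subset\Omega$.
Let $a\in\Omega_1$ and $b\in\Omega_2$, and let $\lambda_1,\dots,\lambda_n$
be the singular values of the identity map
$T_b\Omega_2\to T_a\Omega_1$. Then
\[
r_\Omega(a+b)\ \ge\ r_{\Omega_1}(a)\prod_{i=1}^n(1+\lambda_i)^{1/n}
\ \ge\ r_{\Omega_1}(a)+r_{\Omega_2}(b).
\]
\end{thm}

\begin{proof}
Choose isometries $U_1:\CC^n\to T_a\Omega_1$ and $U_2:\CC^n\to T_b\Omega_2$
with $U_1^{-1}U_2=\diag(\lambda_i)$. Their ordinary determinants have
moduli $r_{\Omega_1}(a)^n$ and $r_{\Omega_2}(b)^n$. Theorem
\ref{ProductThm}, applied to the addition map
$\Omega_1\times\Omega_2\to\Omega$, bounds the modulus of the ordinary
determinant of $U_1+U_2$ by $r_\Omega(a+b)^n$. This is the first
inequality. The second follows from
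$\prod(1+\lambda_i)^{1/n}\ge1+\prod\lambda_i^{1/n}$, since
$\prod\lambda_i^{1/n}=r_{\Omega_2}(b)/r_{\Omega_1}(a)$.
\end{proof}

When all three domains are the tube over an orthant, the first inequality
is an identity.

\begin{thebibliography}{CY2}

\bibitem[Ah]{Ah} L.V. Ahlfors, An extension of Schwarz's lemma, Trans.
Amer. Math. Soc. 43 (1938), 359--364.

\bibitem[An]{An} B. Andrews, Moduli of continuity, isoperimetric profiles,
and multi-point estimates in geometric heat equations, in: Surveys in
Differential Geometry XIX, International Press, 2015, 1--47.

\bibitem[AR]{AR} S. Artstein-Avidan, Y.A. Rubinstein, Analysis of
polarity, arXiv:1312.2516.

\bibitem[Bo]{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack
et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
d\'eg\'en\'er\'es, Ann. Inst. Fourier 19 (1969), 277--304.

\bibitem[C1]{C1} E. Calabi, Improper affine hyperspheres of convex type
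and a generalization of a theorem by K. J\"orgens, Michigan Math. J. 5
(1958), 105--126.

\bibitem[C2]{C2} E. Calabi, Complete affine hyperspheres I, in: Symposia
Mathematica X, Academic Press, 1972, 19--38.

\bibitem[Ch]{Ch} B.-Y. Chen, Lectures on Bergman theory (the first part),
arXiv:2611.22347.

\bibitem[CY1]{CY1} S.-Y. Cheng, S.-T. Yau, On the regularity of the \MA
equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$, Comm. Pure
Appl. Math. 30 (1977), 41--68.

\bibitem[CY2]{CY2} S.-Y. Cheng, S.-T. Yau, On the existence of a complete
K\"ahler metric on noncompact complex manifolds and the regularity of
Fefferman's equation, Comm. Pure Appl. Math. 33 (1980), 507--544.

\bibitem[Fo]{Fo} D.J.F. Fox, A Schwarz lemma for K\"ahler affine metrics
and the canonical potential of a proper convex cone, Ann. Mat. Pura Appl.
194 (2015), 1--42.

\bibitem[Fr]{Fr} S. Frankel, Applications of affine geometry to geometric
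function theory in several complex variables I, Proc. Sympos. Pure Math.
52, Part 2 (1991), 183--208.

\bibitem[Gi]{Gi} S. Gigena, On a conjecture by E. Calabi, Geom. Dedicata
11 (1981), 387--396.

\bibitem[GB]{GB} L. Gurvits, H. Barnum, Largest separable balls around the
maximally mixed bipartite quantum state, Phys. Rev. A 66 (2002), 062311.

\bibitem[Hi]{Hi} R. Hildebrand, Canonical barriers on convex cones, Math.
Oper. Res. 39 (2014), 841--850.

\bibitem[HS]{HS} J. Hu, L. Sheng, Convexity of the potential function of
the Einstein--K\"ahler metric on a convex domain, arXiv:2603.10530.

\bibitem[IL]{IL} H. Ishii, P.-L. Lions, Viscosity solutions of fully
nonlinear second-order elliptic partial differential equations, J.
Differential Equations 83 (1990), 26--78.

\bibitem[J]{J} K. J\"orgens, \"Uber die L\"osungen der
Differentialgleichung $rt-s^2=1$, Math. Ann. 127 (1954), 130--134.

\bibitem[Kn]{Kn} G. Knese, A Schwarz lemma on the polydisk, Proc. Amer.
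Math. Soc. 135 (2007), 2759--2768.

\bibitem[Le]{Le} D.R. Lewis, Ellipsoids defined by Banach ideal norms,
Mathematika 26 (1979), 18--29.

\bibitem[LN]{LN} C. Loewner, L. Nirenberg, Partial differential equations
invariant under conformal or projective transformations, in:
Contributions to Analysis, Academic Press, 1974, 245--272.

\bibitem[MY]{MY} N. Mok, S.-T. Yau, Completeness of the \KE metric on
bounded domains and the characterization of domains of holomorphy by
curvature conditions, Proc. Sympos. Pure Math. 39, Part 1 (1983), 41--59.

\bibitem[Ni]{Ni} L. Ni, General Schwarz lemmata and their applications,
arXiv:1907.11337.

\bibitem[P]{P} A.V. Pogorelov, On the improper convex affine hyperspheres,
Geom. Dedicata 1 (1972), 33--46.

\bibitem[Ro]{Ro} H.L. Royden, The Ahlfors--Schwarz lemma in several
complex variables, Comment. Math. Helv. 55 (1980), 547--558.

\bibitem[SY]{SY} R. Schoen, S.-T. Yau, Lectures on Differential Geometry,
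International Press, 1994.

\bibitem[T]{T} A. Tamburelli, Positivity of simplicial volume of convex
projective manifolds, arXiv:2611.20237.

\bibitem[Y]{Y} S.-T. Yau, A general Schwarz lemma for K\"ahler manifolds,
Amer. J. Math. 100 (1978), 197--203.

\end{thebibliography}

\end{document}
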